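\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\ext}{{\rm d}}
\newcommand{\go}{{\mathring g}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\loc}{{\rm loc}}

\begin{document}

\title[Yang--Mills equations with arbitrary boundary data]{The conformally compact Yang--Mills equations with arbitrary boundary data}
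\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the Dirichlet problem at infinity for the Yang--Mills equations with compact structure group on every conformally compact manifold of dimension $d\geq4$. The boundary connection is arbitrary, subject only to a necessary extension condition on its bundle. The solution is smooth outside a compact interior set of Hausdorff dimension at most $d-5$, and this bound is optimal. At infinity it has a complete polyhomogeneous expansion, and it is smooth up to the boundary exactly when the obstruction current of Gover, Latini, Waldron and Zhang vanishes. Their finite order formal solutions are thus realized by exact global ones. The proof includes a codimension five regularity theorem for Yang--Mills minimizers in all dimensions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a compact Lie group and let $A$ be a connection, with curvature $F$, on a principal $G$-bundle over a Riemannian manifold. The critical points of the energy $\int|F|^2$ are the solutions of the \emph{Yang--Mills equations}
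\begin{equation}\label{YM}
\ext_A^*F=0\,.
\end{equation}
We study the Dirichlet problem at infinity for these equations, which arises in the AdS/CFT correspondence~\cite{Wi}.

Let $(M,g)$ be a compact Riemannian $d$-manifold with boundary $\Sigma$ and interior $M_+$, and let $\sigma$ be a defining function for $\Sigma$. The metric $\go=\sigma^{-2}g$ on $M_+$ is called \emph{conformally compact}. For this metric $\ext_A^*F=-\sigma j[A]$, where
$$
j_b[A]:=\sigma\nabla^aF_{ab}-(d-4)(\nabla^a\sigma)F_{ab}
$$
is computed using $g$. Gover, Latini, Waldron and Zhang solved the equation $j[A]=0$ asymptotically. For $d\geq4$ they proved~\cite[Theorem 1.2]{GLWZ} that every smooth connection $\bar A$ over $\Sigma$ is induced by a smooth connection $A_0$ with
\begin{equation}\label{formal}
j[A_0]=\sigma^{d-4}k\,,\qquad k\mbox{ smooth up to }\Sigma\,.
\end{equation}
The \emph{obstruction current} $\bar k:=k|_\Sigma$ is tangential and does not depend on the choice of $A_0$~\cite[Section 4.1]{GLWZ}. The condition $\bar k=0$ is their higher conformal Yang--Mills equation. It is studied further in~\cite{BGKW,Ji}, and the renormalized energy of interior solutions is studied in~\cite{GLWZ2}.

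Less is known about exact solutions. When $d=4$, conformal invariance reduces the question to the ordinary Dirichlet problem, which was treated by Marini~\cite{Mar}. For $d\geq5$ and nonabelian $G$, the general existence results that we know of are perturbative. Usula~\cite{Us} solved the problem for data close to the boundary value of a nondegenerate solution; see~\cite{dL} for the coupling to gravity. We consider the problem without any smallness assumption.

\begin{problem}\label{problem}
Given a smooth connection $\bar A$ on a principal $G$-bundle $\bar P$ over $\Sigma$, find a connection $A$ that induces $\bar A$ and satisfies $j[A]=0$ on $M_+\setminus S$, where the compact set $S\subset M_+$ is as small as possible.\hfill$\blacksquare$
\end{problem}

Call $\bar P$ \emph{fillable} if there is a compact set $Z\subset M_+$, of Hausdorff measure $\cH^{d-3}(Z)=0$, such that $\bar P$ extends to a bundle over $M\setminus Z$ carrying a smooth connection of finite $g$-energy. In~\cite{GLWZ,Us} the bundle is defined on all of $M$, so this holds with $Z=\emptyset$. Let $r$ be the $g$-distance to $\Sigma$. We pull $\bar P$ and $\bar A$ back to a geodesic collar $[0,r_1]\times\Sigma$ without changing notation. Our main result is the following.

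\begin{theorem}\label{main}
Let $(M,\go)$ be conformally compact with $d\geq4$, and let $\bar A$ be any smooth connection on a fillable bundle $\bar P$. Then there exist a compact set $S\subset M_+$, a principal $G$-bundle $P$ over $M\setminus S$ equal to $\bar P$ near $\Sigma$, and a smooth connection $A$ on $P$ over $M_+\setminus S$, such that
$$
j[A]=0
$$
and the following hold.
\begin{enumerate}[(i)]
\item The set $S$ is empty if $d=4$, finite if $d=5$, and of Hausdorff dimension at most $d-5$ if $d\geq 6$. The curvature is square integrable near $S$.
\item Near $\Sigma$ one has $A=\bar A+b(r)$, where $b$ has no $\ext r$ component and
$$
b\sim\sum_{\ell\geq1}\ \sum_{0\leq m\leq\ell/(d-3)}r^\ell(\log r)^m\,b_{\ell,m}\,,\qquad b_{\ell,m}\in\Gamma(T^*\Sigma\otimes\ad\bar P)\,.
$$
The coefficients are smooth, and the expansion may be differentiated any number of times.
\item The first logarithmic coefficient is
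$$
b_{d-3,1}=-\tfrac1{d-3}\,|\ext\sigma|_g^{d-5}\,\bar k\,,
$$
and $A$ is smooth up to $\Sigma$ if and only if $\bar k=0$.
\end{enumerate}
\end{theorem}

\noindent
The proof is completed in Section~\ref{asymptotics}. The conclusion implies that $\bar P$ is fillable, so that hypothesis is necessary. No Einstein or curvature condition is imposed on $\go$. Unlike the formal theory, the proof uses compactness of $G$. As in Sedlacek's work in four dimensions~\cite{Se}, the bundle $P$ is produced by a minimization and is not prescribed away from $\Sigma$. We make no uniqueness claim.

The bound on the singular set cannot be improved.

\begin{proposition}\label{sharp}
For each $d\geq5$ there are a conformally compact hyperbolic $d$-manifold and a fillable $SU(2)$-bundle over its boundary such that every solution of Problem~\ref{problem} has $\cH^{d-5}(S)>0$.
\end{proposition}

There are nevertheless situations in which Theorem~\ref{main} gives solutions without singularities in all dimensions. The first one below characterizes the higher Yang--Mills equation by exact extendability. The second needs no nondegeneracy assumption.

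\begin{corollary}\label{cor}
Let $(M,\go)$ be conformally compact with $d\geq4$.
\begin{enumerate}[(i)]
\item Every smooth connection on any $G$-bundle over $\Sigma$ is the boundary value of a solution of $j[A]=0$ on some collar. This solution can be chosen smooth up to $\Sigma$ if and only if $\bar k=0$.
\item If $\bar A$ is sufficiently close in $C^\infty$ to the boundary value of a flat connection over $M$, then Theorem~\ref{main} holds with $S=\emptyset$.
\end{enumerate}
\end{corollary}

We obtain $A$ by minimizing the energy relative to the formal solution~\eqref{formal}. For $d\geq5$ this problem is supercritical, so we need a class of rough connections with good compactness and regularity properties. On a bounded open set $\Omega\subset\R^d$ we use
$$
\cA(\Omega):=\{A\in L^2(\Omega,\wedge^1\otimes\mathfrak g)\ :\ F_A:=\ext A+A\wedge A\in L^2\}\,,
$$
where $\ext A$ is taken in distributions. Gauge transformations are maps in $W^{1,2}(\Omega,G)$. Given a smooth metric on $\bar\Omega$, call $A\in\cA(\Omega)$ a \emph{minimizer} if $\int|F_A|^2\leq\int|F_{A'}|^2$ for every $A'\in\cA(\Omega)$ such that $A'-A$ has compact support.

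\begin{theorem}\label{interior}
Let $d\geq4$. Outside a relatively closed set $S\subset\Omega$, a minimizer is locally gauge equivalent to a smooth solution of~\eqref{YM}. The set $S$ is empty if $d=4$, discrete if $d=5$, and of Hausdorff dimension at most $d-5$ if $d\geq6$.
\end{theorem}

\noindent
This is proved in Section~\ref{regularity}. The closest earlier work is that of Petrache and Rivi\`ere, who introduced a subclass of $\cA$ defined by slicing. They treated existence of minimizers, with isolated singularities, on the five-ball~\cite{PR1}, and weak closure in all dimensions~\cite{PR2}; the latter paper announces partial regularity as future work. Caniato and Rivi\`ere~\cite{CR} corrected an estimate of~\cite{PR1} and proved partial regularity of stationary weak connections for $d=5$. Small energy regularity in all dimensions was proved for approximable connections by Meyer and Rivi\`ere~\cite{MR}, and for admissible ones by Tao and Tian~\cite{TT}.

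We avoid slicing by working in the gauge that minimizes the $L^2$ norm of $A$. This gauge was studied for $SU(2)$ in four dimensions by Wang~\cite{Wa}. In Section~\ref{weak} we combine a nonabelian Poincar\'e inequality with the comparison argument of Hardt, Kinderlehrer and Lin~\cite{HKL} to show that it obeys a reverse H\"older inequality. That inequality yields both compactness and regularity. The minimization is carried out in Section~\ref{relative}.

\subsection{Conventions and Analytic Tools}

We regard $G$ as a closed subgroup of an orthogonal group and use the Hilbert--Schmidt norm on matrices. Thus
\begin{equation}\label{gauge}
A^u:=u^{-1}Au+u^{-1}\ext u\,,\qquad \ext u=uA^u-Au\,,\qquad|\ext u|\leq|A|+|A^u|\,.
\end{equation}
Balls $B_R(x)\subset\R^d$ are Euclidean, and $B_R:=B_R(0)$. When the centre $x$ is understood we write
$$
[h]_{p,R}:=\Big(\frac1{|B_R|}\int_{B_R(x)}|h|^p\Big)^{1/p}.
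$$
Throughout, $q:=2d/(d+2)$ and $Ih(y):=\int|y-z|^{1-d}h(z)\,\ext z$. Metrics $\gamma$ on $B_1$ range over a family that is bounded in $C^\infty$ together with the inverse metrics. Constants may depend on these bounds, on $d$ and on $G$. Rescaling a smaller ball to $B_1$ preserves the bounds.

Put $D:=\ext+\ext^*_\gamma$. If a form $h$ and $Dh$ are integrable on $B_R(x)\subset B_1$, then
\begin{equation}\label{potential}
|h|\leq C[h]_{1,R}+C\,I\big(1_{B_R(x)}|Dh|\big)
\end{equation}
at all Lebesgue points of $h$ in $B_{R/2}(x)$. To see this, rescale to $R=1$ and apply a parametrix of the first order elliptic operator $D$ to a cutoff of $h$. The kernel of the parametrix is bounded by $C|y-z|^{1-d}$.

We also use three published results.

\smallskip\noindent
\emph{Extension}~\cite[Section 6]{HL}, \cite{HKL}. Let $K\subset\R^n$ be a closed, connected, simply connected submanifold and $B\subset\R^d$ a ball. If $v\in W^{1,2}(B,\R^n)$ has trace in $K$, there is $w\in W^{1,2}(B,K)$ with the same trace and $\int|\ext w|^2\leq C(d,K)\int|\ext v|^2$.

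\smallskip\noindent
\emph{Gehring's lemma}~\cite[Chapter V, Proposition 1.1]{Gi}. Suppose that $h\in L^2(B_1)$, that $H\in L^p(B_1)$ with $p>1$, and that $[h]_{2,R/2}^2\leq C[h]_{q,R}^2+[H]_{1,R}$ on all balls in $B_1$. Then $h\in L^{2+\eta}_\loc$, where $\eta>0$ and the local bounds depend only on $d,p,C,\|h\|_{L^2}$ and $\|H\|_{L^p}$.

\smallskip\noindent
\emph{Adams' inequality}~\cite{Ad}. Let $\|h\|_{p;s}:=\sup R^s[h]_{p,R}$, the supremum being over all balls in $\R^d$. If $p,s>1$ and $ps\leq d$, then $\|Ih\|_{ps/(s-1);\,s-1}\leq C\|h\|_{p;s}$.

\section{Weak Connections}\label{weak}

If $A\in\cA(\Omega)$, then $\ext A\in L^1$. Mollification therefore justifies the Leibniz rule for $\ext(A^u)$ when $u\in W^{1,2}(\Omega,G)$. It follows that $A^u\in\cA(\Omega)$ and $F_{A^u}=u^{-1}F_Au$. In particular, being a minimizer is preserved by gauge transformations. It is also preserved by restriction to open subsets.

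\subsection{A Poincar\'e Inequality}

The following lemma averages the radial gauge over its centre, as is done for the linear Poincar\'e lemma in~\cite{IL}. For the flat case see~\cite{AK}.

\begin{lemma}\label{poincare}
For each $A\in\cA(B_R)$ there is $u\in W^{1,2}(B_R,G)$ with
$$
\|A^u\|_{L^2(B_R)}\leq CR\,\|F_A\|_{L^2(B_R)}\,.
$$
\end{lemma}

\begin{proof}
Take $R=1$. For $p\in B_1$ and $h\geq0$, put $T_ph(x):=\int_0^1h((1-t)p+tx)\,\ext t$. Apply Jensen's inequality, and integrate first in $x$ when $t\geq\frac12$ and first in $p$ otherwise. This gives
\begin{equation}\label{average}
\int_{B_1}\|T_ph\|_{L^s(B_1)}^s\,\ext p\leq C\|h\|_{L^s(B_1)}^s\,,\qquad s=1,2\,.
\end{equation}
If $A$ is smooth, parallel transport along rays from $p$ gives a gauge $u$ in which
$$
A^u(x)=\int_0^1t\,\iota_{x-p}F_{A^u}((1-t)p+tx)\,\ext t\,,\qquad\mbox{so that}\quad|A^u|\leq2T_p|F_A|\,.
$$

In general, dilation and mollification give forms $A_i$, smooth on $\bar B_1$, with $A_i\to A$ in $L^2$ and $\ext A_i\to\ext A$ in $L^1$. Their curvatures $F_i$ converge to $F_A$ in $L^1$, and we may assume $\sum\|F_i-F_A\|_{L^1}<\infty$. By~\eqref{average} there is a point $p$ for which
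$$
\big\|T_p|F_A|\big\|_{L^2}\leq C\|F_A\|_{L^2}\quad\mbox{and}\quad T_p|F_i|\to T_p|F_A|\ \mbox{ in }L^1\,.
$$
Let $u_i$ be the radial gauge of $A_i$ centred at $p$. Then $|\ext u_i+A_iu_i|\leq2T_p|F_i|$, so the $\ext u_i$ are equi-integrable. A subsequence of $u_i$ converges, weakly in $W^{1,1}$ and almost everywhere, to a $G$-valued map $u$ with $|\ext u+Au|\leq2T_p|F_A|$. Thus $u\in W^{1,2}$ and the estimate holds.
\end{proof}

The same idea shows that the connections in the definition of fillability belong locally to $\cA$.

\begin{lemma}\label{fill}
Let $Z\subset\bar B_1$ be compact with $\cH^{d-3}(Z)=0$, and let a bundle over $B_1\setminus Z$ carry a smooth connection of finite energy. Then the bundle has a smooth trivialization outside a compact $\cH^{d-2}$-null set in which the connection form lies in $\cA(B_1)$. Transition functions between such trivializations lie in $W^{1,2}$.
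\end{lemma}

\begin{proof}
By~\eqref{average}, choose $p\notin Z$ with $T_p|F|\in L^2$. Let $Z'$ consist of the points $x\in\bar B_1$ for which the segment $[p,x]$ meets $Z$. This set is compact and lies in a Lipschitz image of $Z\times[0,1]$, so $\cH^{d-2}(Z')=0$. Outside $Z'$ the radial gauge is smooth, and its connection form obeys $|A|\leq2T_p|F|$.

Since $\cH^{d-2}(Z')=0$, there are cutoffs $0\leq\eta_i\leq1$, vanishing near $Z'$, with $\eta_i\to1$ almost everywhere and $\|\ext\eta_i\|_{L^2}\to0$. Multiplying test forms by $\eta_i$ shows that $\ext A=F-A\wedge A$ holds across $Z'$. The same argument applies to Equation~\eqref{gauge} for a transition function.
\end{proof}

\subsection{Minimal Gauges}

Fix a metric $\gamma$ and a smooth $\mathfrak g$-valued one-form $A_0$ on $\bar B_1$. We say that $A\in\cA(B_1)$ is in a \emph{minimal gauge relative to $A_0$} if
$$
\|A-A_0\|_{L^2(\gamma)}\leq\|A^u-A_0\|_{L^2(\gamma)}
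$$
for all gauge transformations $u$ equal to $1$ outside a compact subset of $B_1$. Such a gauge always exists, since the direct method gives a minimum of $\|\ext u+Au-uA_0\|_{L^2(\gamma)}$ over all of $W^{1,2}(B_1,G)$. Varying by $u=\exp(t\xi)$ gives the Coulomb condition
\begin{equation}\label{coulomb}
\ext_{A_0}^*(A-A_0)=0\,.
\end{equation}

\begin{proposition}\label{reverse}
If $A$ is in a minimal gauge relative to $A_0$, then on every ball $B_R(x)\subset B_1$,
$$
[A]_{2,R/2}\leq C\big([A]_{q,R}+R\,[F_A]_{2,R}+\|A_0\|_{C^1}\big)\,.
$$
\end{proposition}

\begin{proof}
All balls in this proof are centred at $x$. Put $\kappa:=\|A_0\|_{C^1}$. Split $\mathfrak g=\mathfrak z\oplus\mathfrak k$ orthogonally into its centre and its semisimple part. The central part of $A$ obeys $|DA_{\mathfrak z}|\leq C(|F_A|+\kappa)$ by~\eqref{coulomb}, so the estimate for it follows from~\eqref{potential}.

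Let $K$ be the compact, simply connected group with Lie algebra $\mathfrak k$. Gauge transformations with values in $K$ act through the homomorphism $K\to G$ and leave $A_{\mathfrak z}$ fixed. Hence $A_{\mathfrak k}$ is in a minimal gauge for $K$. A change of norm on $\mathfrak k$ affects only the constants below, so we may assume that $G=K$.

By Lemma~\ref{poincare} choose $v$ on $B_R$ such that $\beta:=A^v$ obeys $[\beta]_{2,R}\leq CR[F_A]_{2,R}$. Let $\bar v$ be the mean of the matrix $v$ over $B_R$. For $R/2\leq s<t<R$, take a cutoff $\eta$ supported in $B_t$, equal to $1$ on $B_s$, with $|\ext\eta|\leq2/(t-s)$. The extension theorem, applied to $(1-\eta)v+\eta\bar v$, gives $w\in W^{1,2}(B_t,K)$ with the same trace as $v$ and
$$
\int_{B_t}|\ext w|^2\leq C\int_{B_t\setminus B_s}|\ext v|^2+\frac C{(t-s)^2}\int_{B_R}|v-\bar v|^2\,.
$$
The map $u=vw^{-1}$, extended by $1$, is an admissible competitor, and $|A^u|=|\beta^{w^{-1}}|\leq|\beta|+|\ext w|$ on $B_t$. Since $|\ext v|\leq|A|+|\beta|$, minimality of the gauge gives
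$$
\int_{B_s}|A|^2\leq C\int_{B_t\setminus B_s}|A|^2+\frac C{(t-s)^2}\int_{B_R}|v-\bar v|^2+C\int_{B_R}(|\beta|^2+\kappa^2)\,.
$$
Add $C\int_{B_s}|A|^2$ to both sides and divide by $C+1$. The coefficient of $\int_{B_t}|A|^2$ is then less than one, and the usual iteration~\cite[Chapter V, Lemma 3.1]{Gi} yields
$$
[A]_{2,R/2}\leq C\big(R^{-1}[v-\bar v]_{2,R}+[\beta]_{2,R}+\kappa\big)\,.
$$
Finally, the Sobolev--Poincar\'e inequality gives $R^{-1}[v-\bar v]_{2,R}\leq C[\ext v]_{q,R}\leq C[A]_{q,R}+C[\beta]_{2,R}$.
\end{proof}

Compactness now follows without any smallness assumption.

\begin{proposition}\label{compact}
Let $A_i\in\cA(B_1)$ have curvatures $F_i$ bounded in $L^2$.
\begin{enumerate}[(i)]
\item There are gauge transformations $u_i$ such that $A_i^{u_i}$ is bounded in $L^2(B_1)$ and a subsequence converges in $L^2_\loc$ to some $A'\in\cA(B_1)$. Along it the curvatures converge weakly to $F_{A'}$.
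\item If $A_i\rightharpoonup A$ weakly in $L^2$, then $A\in\cA(B_1)$ and $F_i\rightharpoonup F_A$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (i), let $A_i':=A_i^{u_i}$ have least Euclidean $L^2$ norm in its gauge orbit. These norms are bounded by Lemma~\ref{poincare}. The functions $H_i(y):=\int_{B_1}|y-z|^{2-d}|F_i(z)|^2\ext z$ are bounded in $L^p(B_1)$ for $p<d/(d-2)$. Moreover $R^2[F_i]_{2,R}^2\leq CH_i(y)$ for every $y\in B_R(x)$. Hence Proposition~\ref{reverse} and Gehring's lemma bound $A_i'$ in $L_\loc^{2+\eta}$, for some $0<\eta\leq2$. Since $\ext A_i'=F_{A_i'}-A_i'\wedge A_i'$ and $\ext^*A_i'=0$, the sequence is also bounded in $W^{1,1+\eta/2}_\loc$. Rellich's theorem and interpolation give a subsequence converging in $L^2_\loc$. This suffices to pass to the limit in the curvature.

For (ii), the $u_i$ are bounded in $W^{1,2}$ by~\eqref{gauge}. Along a subsequence they converge weakly and almost everywhere to some $u$, and~\eqref{gauge} gives $A'=A^u$. Thus $A\in\cA(B_1)$ and $F_i=u_iF_{A_i'}u_i^{-1}\rightharpoonup uF_{A'}u^{-1}=F_A$. The limit does not depend on the subsequence.
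\end{proof}

\section{Regularity of Minimizers}\label{regularity}

A minimizer $A$ may be compared with $A+t\varphi$, for $\varphi$ smooth and compactly supported. Hence it solves~\eqref{YM} in distributions. It may also be compared with its pullbacks under the flow of a compactly supported vector field $X$, which gives
\begin{equation}\label{stationary}
\int\big(|F|^2\operatorname{div}X-2\langle\iota_aF,\iota_bF\rangle\nabla^aX^b\big)\,\ext{\rm Vol}(\gamma)=0\,.
\end{equation}
Price's monotonicity formula~\cite{Pr,Ti} follows from~\eqref{stationary} alone, by taking $X$ radial. It states that $e^{C\rho}\rho^{4-d}$ times the energy in the geodesic ball of radius $\rho$ about a point is nondecreasing for small $\rho$.

\subsection{Small Energy}

The last step of the following proof is a Morrey space iteration of the kind used in~\cite{MR,TT}. The first two steps supply the integrability that it needs.

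\begin{proposition}\label{epsilon}
There is $\varepsilon_0>0$ with the following property. Let $A\in\cA(B_1)$ be a minimizer, in a minimal gauge relative to $A_0$, with
$$
\|A\|_{L^2}+\|F\|_{L^2}+\|A_0\|_{C^1}\leq\varepsilon\,,\qquad 0<\varepsilon\leq\varepsilon_0\,.
$$
Then $A$ is smooth on $B_{1/8}$, and each of its derivatives is bounded there in terms of $C^\infty$ bounds for $\gamma$, $\gamma^{-1}$ and $A_0$.
\end{proposition}

\begin{proof}
Put $f:=(|F|+\varepsilon)1_{B_1}$. By~\eqref{coulomb} and monotonicity,
\begin{equation}\label{start}
|DA|\leq C(|A|^2+f)\,,\qquad R^2[f]_{2,R}\leq C\varepsilon\quad(x\in B_{1/2},\ R\leq\tfrac12)\,.
\end{equation}

\emph{Step 1: smallness at all scales.} Fix $x\in B_{1/2}$ and set
$$
\alpha(R):=R[A]_{2,R}\,,\qquad\phi(R):=R^2[f]_{2,R}+\varepsilon R\leq C\varepsilon\,.
$$
Let $\theta\leq\frac14$. By~\eqref{potential}, on $B_{2\theta R}(x)$ we have $|A|\leq C\alpha(R)/R+e$, where
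$$
0\leq e\leq\min\big\{|A|,\ C\,I\big(1_{B_R(x)}(|A|^2+f)\big)\big\}\,.
$$
Thus $R[e]_{2,2\theta R}\leq C_\theta\alpha(R)$ and $R[e]_{1,2\theta R}\leq C_\theta(\alpha(R)^2+\phi(R))$. Since $1<q<2$, interpolation and Young's inequality give $R[e]_{q,2\theta R}\leq\alpha(R)+C_\theta(\alpha(R)^2+\phi(R))$. Proposition~\ref{reverse} on $B_{2\theta R}(x)$ now yields
$$
\alpha(\theta R)\leq C\theta\,\alpha(R)+C_\theta\big(\alpha(R)^2+\phi(R)\big)\,,
$$
with $C$ independent of $\theta$. Fix $\theta$ so that $C\theta\leq\frac12\theta^{3/4}$. For $\varepsilon_0$ small, induction starting from $\alpha(\frac12)\leq C\varepsilon$ shows that, for all $R\leq\frac12$,
\begin{equation}\label{decay}
\alpha(R)\leq C\varepsilon\,,\qquad\alpha(\theta R)\leq\theta^{3/4}\alpha(R)+C\phi(R)\,.
\end{equation}

\emph{Step 2: higher integrability.} Let $m(x):=\sup_{R\leq1/2}[f]_{2,R}$. This is at least $\varepsilon$ and is finite almost everywhere. Put $\rho:=\frac12(\varepsilon/m(x))^{1/2}$. For $R\leq\rho$ we have $\phi(R)\leq C\varepsilon R/\rho$, so~\eqref{decay} gives $\alpha(R)\leq C\varepsilon(R/\rho)^{3/4}$. At a Lebesgue point $x$, apply~\eqref{potential} on $B_\rho(x)$ and split the potential over the radii $R_i=2^{-i}\rho$. We find
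$$
|A(x)|\leq\frac{C\varepsilon}\rho+C\sum_{i\geq0}\Big(\frac{\alpha(R_i)^2}{R_i}+R_i\,m(x)\Big)\leq\frac{C\varepsilon}\rho\leq C\big(\varepsilon\,m(x)\big)^{1/2}\,.
$$
Let ${\sf M}$ be the Hardy--Littlewood maximal operator. On a ball $B_R(y)\subset B_{1/2}$, the bound~\eqref{start} gives $m^2\leq{\sf M}h+C\varepsilon^2R^{-4}$ with $h:=f^21_{B_{2R}(y)}$. By the weak type $(1,1)$ inequality, the mean of $({\sf M}h)^{7/8}$ over this ball is at most $C(R^{-d}\|h\|_{L^1})^{7/8}\leq C(\varepsilon^2R^{-4})^{7/8}$. Hence
\begin{equation}\label{higher}
R\,[A]_{7/2,R}\leq C\varepsilon\quad\mbox{on all balls in }B_{1/2}\,.
\end{equation}

\emph{Step 3: boundedness.} On $B_{1/2}$ we now have $A\in L^{7/2}$ and $\ext A\in L^{7/4}$. Mollification then gives $\ext(A\wedge A)=\ext A\wedge A-A\wedge\ext A$, so the Bianchi identity holds. Together with~\eqref{YM} it shows that $DF$ is bilinear in $A$ and $F$, so $|DF|\leq C|A||F|$.

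For $x\in B_{1/4}$ and $R\leq\frac18$ define
$$
N_A(R):=\|A1_{B_R(x)}\|_{7/2;1}\,,\qquad N_F(R):=\|F1_{B_R(x)}\|_{7/4;2}\,.
$$
Both are at most $C\varepsilon$, by~\eqref{start} and~\eqref{higher}. Adams' inequality gives
$$
\|Ih\|_{7/4;2}\leq C\|h\|_{7/6;3}\,,\qquad\|Ih\|_{7/2;1}\leq C\|h\|_{7/4;2}\,.
$$
So~\eqref{potential} and H\"older's inequality imply, for every $\tau\leq\frac12$,
\begin{align*}
N_F(\tau R)&\leq C(\tau^2+\varepsilon)N_F(R)\,,\\
N_A(\tau R)&\leq C(\tau+\varepsilon)N_A(R)+CN_F(R)+C\varepsilon R^2\,.
\end{align*}
Choose $\tau$, and then $\varepsilon_0$, so that $C(\tau^2+\varepsilon)\leq\tau^{3/2}$ and $C(\tau+\varepsilon)\leq\tau^{3/4}$. Iteration gives $N_F(R)\leq CR^{3/2}$ and $N_A(R)\leq CR^{3/4}$. Therefore $[DA]_{1,R}+[DF]_{1,R}\leq CR^{-3/4}$, and~\eqref{potential} bounds $A$ and $F$ on $B_{1/4}$.

Finally, $DA$ and $DF$ are polynomials in $(A,F)$ with smooth coefficients. Interior $L^p$ and Schauder estimates complete the proof.
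\end{proof}

\subsection{The Singular Set}

Let $S$ be the relatively closed set of points near which a minimizer $A$ is not gauge equivalent to a smooth form. On any small ball we may pass to the gauge of least $L^2$ norm and use Lemma~\ref{poincare} and Proposition~\ref{epsilon}. This gives $\varepsilon_1>0$ such that
\begin{equation}\label{density}
\int_{B_R(x)}|F|^2\geq\varepsilon_1R^{d-4}\quad\mbox{whenever }x\in S,\ R\leq1\mbox{ and }B_R(x)\subset\Omega\,.
\end{equation}
In particular $S=\emptyset$ when $d=4$.

For $d\geq5$ we must exclude concentration of energy along a plane of codimension four, as in the blow-up analysis of~\cite{Lin,Ti}. We do so by shrinking the concentrating part of the connection to zero size, in the spirit of the dipole construction of~\cite{BCL}.

\begin{lemma}\label{dipole}
Let $d\geq5$, and let $A_i$ be minimizers on balls exhausting $\R^d$, for metrics $\gamma_i$ that converge to the Euclidean metric in $C^\infty_\loc$. Suppose that their energy measures converge weakly to $c\,\cH^{d-4}|_V$, where $V$ is a linear subspace of dimension $d-4$. Then $c=0$.
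\end{lemma}

\begin{proof}
Use coordinates $(y,z)\in V\times\R^4$, and fix $L>1$ and $R=L+4$. By Proposition~\ref{compact} on $B_{2R}$, we may assume that $A_i$ converges in $L^2(B_R)$. The limit is flat, because $F_i\to0$ in $L^2_\loc$ away from $V$. By Lemma~\ref{poincare}, one further gauge transformation makes the limit zero. Now put each $A_i$ in the gauge of least $L^2(B_R,\gamma_i)$ norm. These norms still tend to zero, so Proposition~\ref{epsilon} shows that
\begin{equation}\label{offV}
A_i\to0\quad\mbox{in }C^\infty_\loc(B_R\setminus V)\,.
\end{equation}

Let $\chi(z)$ be a cutoff supported in $|z|<1$ and equal to $1$ for $|z|\leq\frac12$. Choose a smooth function $\lambda:V\to[0,1]$, with $|\ext\lambda|\leq2$, that vanishes exactly for $|y|\leq L$ and equals $1$ for $|y|\geq L+1$. Put $\Phi(y,z):=(y,z/\lambda(y))$ and
$$
\beta_i:=\Phi^*(\chi A_i)\ \mbox{ where }|z|<\lambda(y)\,,\qquad\beta_i:=0\ \mbox{ elsewhere}\,.
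$$
Where $|z|<\lambda$ we have $|\ext\Phi|\leq C/\lambda$, and the Jacobian of $\Phi$ is $\lambda^{-4}$. So for almost every $y$ with $\lambda(y)>0$,
\begin{equation}\label{slices}
\int|\beta_i|^2\ext z\leq C\lambda^2\int|\chi A_i|^2\ext z\,,\qquad\int|F_{\beta_i}|^2\ext z\leq C\int|F_{\chi A_i}|^2\ext z\,,
\end{equation}
where $C$ does not depend on $L$.

To see that $\beta_i\in\cA(B_R)$, replace $\lambda$ by $\eta+(1-\eta)\lambda$ with $0<\eta<1$. Then $\Phi$ is a diffeomorphism, so the resulting forms lie in $\cA(B_R)$ and obey~\eqref{slices}. By those bounds they converge to $\beta_i$ in $L^2$ as $\eta\to0$, with curvatures bounded in $L^2$. This proves the claim.

The form $\hat A_i:=\beta_i+(1-\chi)A_i$ agrees with $A_i$ outside $Q:=\{|y|\leq L+1,\ |z|\leq1\}$. Where both summands are nonzero we have $\frac12\leq|z|\leq\lambda$. Hence~\eqref{offV} shows that $F_{\hat A_i}-F_{\beta_i}$ and $F_{\chi A_i}-F_i$ tend to zero uniformly on $Q$. Also $F_{\beta_i}=0$ for $|y|<L$. Since $A_i$ is a minimizer,~\eqref{slices} gives
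$$
\int_Q|F_i|^2\leq C\int_{Q\cap\{|y|\geq L\}}|F_i|^2+o(1)\,.
$$
In the limit, $c(L+1)^{d-4}\leq Cc\big((L+1)^{d-4}-L^{d-4}\big)$. For large $L$ this forces $c=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{interior}]
Let $d\geq5$. We apply Federer's dimension reduction~\cite[Appendix A]{Si} to energy measures.

Fix $x_0\in S$ and linear coordinates in which $\gamma(x_0)$ is Euclidean. Consider the pullbacks $A_i$ of $A$ under maps $y\mapsto x_i+\rho_iy$, where $x_i\to x_0$ and $\rho_i\to0$. They are minimizers for rescaled metrics that converge to the Euclidean one. Let $\cM$ be the set of all weak limits of their energy measures. By monotonicity, $R^{4-d}\mu(B_R(y))$ is nondecreasing in $R$ and uniformly bounded for $\mu\in\cM$. The set $\cM$ is closed under weak limits and under the rescalings $\mu\mapsto\rho^{4-d}\mu(y+\rho\,\cdot)$. Define
$$
S_\mu:=\{y\ :\ \mu(\bar B_R(y))\geq\varepsilon_1R^{d-4}\mbox{ for all }R>0\}\,.
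$$
If $\mu_i\to\mu$, then limits of points of $S_{\mu_i}$ lie in $S_\mu$. By~\eqref{density}, so do limits of singular points of a sequence $A_i$ defining $\mu$.

Suppose that $\mu$ is a blow-up at a fixed point, either of the energy measure of $A$ at $x_0$ or of a member of $\cM$. Then $\mu\in\cM$, and $R^{4-d}\mu(B_R)$ is constant. Apply~\eqref{stationary}, with $X=\psi(y)y$, to a sequence defining $\mu$:
$$
\int|F_i|^2\big((d-4)\psi+y\cdot\nabla\psi\big)=2\int\langle\iota_yF_i,\iota_{\nabla\psi}F_i\rangle+o(1)\,.
$$
For radial nonincreasing $\psi$ the left side tends to zero, so $\iota_yF_i\to0$ in $L^2_\loc$. Hence $\int((d-4)\psi+y\cdot\nabla\psi)\,\ext\mu=0$ for every test function $\psi$. Thus $\mu$ is a \emph{cone}, meaning that it is invariant under rescaling about $0$. It follows that a blow-up of $\mu$ at $y\neq0$ is a cone that is also invariant under translation along $y$.

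Assume that $\cH^t(S)>0$ for some $t>d-5$. Recall that $\cH^t$-almost every point of a set has positive upper density for the Hausdorff content $\cH^t_\infty$, and that this content is upper semicontinuous along convergent sequences of compact sets. Choosing $x_0$ to be such a point of $S$, we obtain a cone $\mu_0\in\cM$ with $\cH^t(S_{\mu_0})>0$.

Now suppose that $\mu_n\in\cM$ is a cone with $\cH^t(S_{\mu_n})>0$, invariant under a subspace $V_n$ of dimension $n\leq d-5$. Since $\cH^t(V_n)=0$, there is a point $y\in S_{\mu_n}\setminus V_n$ of positive upper density. Blowing up there gives a cone $\mu_{n+1}$ with $\cH^t(S_{\mu_{n+1}})>0$, invariant under $V_n+\R y$.

We arrive at a nonzero cone that is invariant under a subspace $V$ of dimension $d-4$. It is the product of Lebesgue measure on $V$ with a dilation invariant Radon measure on $\R^4$. The latter is a point mass at $0$, which contradicts Lemma~\ref{dipole}. Hence $\dim S\leq d-5$.

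Finally let $d=5$, and suppose that points $x_i\neq x_0$ of $S$ converge to $x_0\in\Omega$. Blowing up at $x_0$ with scales $|x_i-x_0|$ gives a cone $\mu$ and a point $0\neq y\in S_\mu$. A blow-up at $y$ is a nonzero cone invariant under a line. This is the same contradiction.
\end{proof}

\section{The Relative Energy}\label{relative}

We return to the setting of Theorem~\ref{main}. From now on, norms, adjoints and integrals refer to $\go$ unless stated otherwise. On the collar write $g=\ext r^2+h_r$ and $\sigma=e^\omega r$, with $\omega$ smooth. A form is \emph{tangential} if it has no $\ext r$ component.

The recursion of~\cite{GLWZ} leading to~\eqref{formal} is local to the collar and preserves $\mathfrak g$-valued forms. It therefore gives a connection $A_0$ on $\bar P$ over $[0,r_1]\times\Sigma$. After a smooth gauge transformation equal to $1$ on $\Sigma$, the form $A_0-\bar A$ is tangential and vanishes at $r=0$. Let $F_0$ be the curvature of $A_0$ and put $J_0:=\ext_{A_0}^*F_0=-\sigma^{d-3}k$. Then
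\begin{equation}\label{sizes}
|F_0|\leq Cr^2\,,\qquad|J_0|\leq Cr^{d-2}\,.
\end{equation}
The volume element is comparable to $r^{-d}\ext r\,\ext x$, so $J_0\in L^2$ because $d\geq4$. This is what allows us to subtract the possibly infinite energy of $A_0$.

For $n>1$, Hardy's inequality $\int_0^tr^{-n}|f|^2\leq(\frac2{n-1})^2\int_0^tr^{2-n}|f'|^2$ holds whenever its left side is finite. Taking $n=d$ and $n=d-2$ gives
\begin{equation}\label{hardy}
\|\beta\|_{L^2(r<t)}\leq C\,\|\ext r\wedge\partial_r\beta\|_{L^2(r<t)}
\end{equation}
when $\beta\in L^2$ is a section of $\ad\bar P$ or a tangential one-form with values in $\ad\bar P$. The constant does not depend on $t\leq r_1$.

Let $U_0:=\{0<r<r_0\}$, where $r_0<r_1$ will be fixed in Lemma~\ref{coercive}. Cover $M_+\setminus U_0$ by finitely many open sets $U_\alpha$, $\alpha\geq1$, each of which is a relatively compact ball in a chart of $M_+$. We use the bundle $\bar P$ over $U_0$ and trivial bundles over the other $U_\alpha$.

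\begin{definition}
A \emph{configuration} $A$ consists of
\begin{enumerate}[(i)]
\item a connection $A_0+a$ over $U_0$ such that $a$ and $F-F_0$ lie in $L^2(U_0)$, and $a$ is tangential on some neighborhood of $\Sigma$;
\item forms $A_\alpha\in\cA(U_\alpha)$ for $\alpha\geq1$;
\item bundle isomorphisms of class $W^{1,2}_\loc$ over the overlaps, which satisfy the cocycle condition and intertwine these connections.\hfill$\blacksquare$
\end{enumerate}
\end{definition}

Configurations exist. Indeed, take $r_1$ so small that the collar misses the set $Z$ in the definition of fillability. Modify the connection given there so that it equals $A_0$ on $U_0$, and apply Lemma~\ref{fill} on each $U_\alpha$.

Let $0\leq\chi\leq1$ be smooth, equal to $1$ near $\Sigma$, and supported in $\{r<r_0\}$. The \emph{relative energy} of a configuration is
\begin{align*}
\cE(A)&:=N(A)^2+2\int\langle\ext_{A_0}^*(\chi F_0),a\rangle+2\int\chi\langle F_0,a\wedge a\rangle\,,\\
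N(A)^2&:=\int(1-\chi)|F|^2+\int\chi|F-F_0|^2\,.
\end{align*}
All of these integrals converge absolutely. If two configurations have the same $a$ near $\Sigma$, then integration by parts in $F-F_0=\ext_{A_0}a+a\wedge a$ gives
\begin{equation}\label{difference}
\cE(A')-\cE(A)=\int\big(|F'|^2-|F|^2\big)\,.
\end{equation}

\begin{lemma}\label{temporal}
For every configuration there is a $W^{1,2}_\loc$ gauge transformation over $U_0$, equal to $1$ near $\Sigma$, that produces a configuration with $a$ tangential on all of $U_0$. It does not change $\cE$.
\end{lemma}

\begin{proof}
Suppose that $a$ is tangential for $r<t$, where $t<r_0$. Translate slightly in $r$, use a partition of unity on $\Sigma$, and mollify. This gives smooth forms $a_i$ on $[t/4,r_0]\times\Sigma$, tangential for $r\leq t/2$, with $a_i\to a$ in $L^2$ and $F_i:=F_{A_0+a_i}\to F$ in $L^1$.

Solve $\partial_ru_i=-a_i(\partial_r)u_i$ with $u_i=1$ for $r\leq t/2$. The form $a_i':=(A_0+a_i)^{u_i}-A_0$ is tangential and equals $a_i$ for $r\leq t/2$. It obeys $\partial_ra_i'=\iota_{\partial_r}(u_i^{-1}F_iu_i-F_0)$, and hence
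$$
|a_i'(r,x)|\leq C_t\int_{t/4}^{r_0}\big(|a_i|+|F_i|+|F_0|\big)(s,x)\,\ext s\,.
$$
The right side converges in $L^1$ to a function in $L^2$. As in Lemma~\ref{poincare}, a subsequence of $u_i$ converges to a gauge transformation $u\in W^{1,2}$ with $\partial_ru=-a(\partial_r)u$. Extend $u$ by $1$ towards $\Sigma$ and adjust the transition functions. The last assertion follows from~\eqref{difference}.
\end{proof}

\begin{lemma}\label{coercive}
Put $\delta:=\|\ext_{A_0}^*(\chi F_0)\|_{L^2}+\|(1-\chi)^{1/2}F_0\|_{L^2(U_0)}$. If $r_0$ is small enough, every configuration with $a$ tangential on $U_0$ satisfies
$$
\|a\|_{L^2}^2+\|F-F_0\|_{L^2(U_0)}^2\leq C\big(N(A)^2+\delta^2\big)\,,\qquad\cE(A)\geq\tfrac12N(A)^2-C\delta^2\,.
$$
\end{lemma}

\begin{proof}
We have $\|F-F_0\|_{L^2(U_0)}^2\leq2N^2+2\delta^2$ and $\partial_ra=\iota_{\partial_r}(F-F_0)$. So~\eqref{hardy} gives the first estimate, with $C$ independent of $r_0$. By~\eqref{sizes},
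$$
\cE\geq N^2-C\delta(N+\delta)-Cr_0^2(N^2+\delta^2)\,.
$$
Fix $r_0$ so that $Cr_0^2\leq\frac14$.
\end{proof}

\begin{proposition}\label{exist}
The relative energy attains its minimum. A minimizing configuration is a minimizer on every coordinate ball that is compactly contained in some $U_\alpha$, $\alpha\geq0$.
\end{proposition}

\begin{proof}
Take a minimizing sequence. By Lemmas~\ref{temporal} and~\ref{coercive} we may assume that the $a_i$ are tangential, and then $N(A_i)$, $\|a_i\|_{L^2}$ and $\|F_i-F_0\|_{L^2(U_0)}$ are bounded. By Lemma~\ref{poincare} we may also assume that the forms over $U_\alpha$, $\alpha\geq1$, are bounded in $L^2$. The transition functions are then bounded in $W^{1,2}_\loc$.

Pass to a subsequence along which all these objects converge weakly and the transition functions converge almost everywhere. The cocycle condition and the relations~\eqref{gauge} pass to the limit. By Proposition~\ref{compact}(ii), the curvatures converge weakly to the curvature of the limit. Hence the limit is a configuration.

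The term $N^2$ is lower semicontinuous, and the term linear in $a$ is continuous. The forms $a_i\wedge a_i=F_i-F_0-\ext_{A_0}a_i$ are bounded in $L^1$ and converge to $a\wedge a$ in distributions. By~\eqref{sizes}, $\chi F_0$ is a uniform limit of test forms on $U_0$. So the last term of $\cE$ also converges, and the limit minimizes $\cE$.

Finally, consider a compactly supported change of the connection in one ball, within the class $\cA$. Conjugating the change by the transition functions defines it over the other sets $U_\alpha$. The result is a configuration with the same $a$ near $\Sigma$, so the last assertion follows from~\eqref{difference}.
\end{proof}

\section{Boundary Asymptotics}\label{asymptotics}

Let $A$ be a minimizing configuration and let $S\subset M_+$ be its singular set. We prove tangential regularity at $\Sigma$ and then integrate in $r$. This is the usual scheme for proving polyhomogeneity; see~\cite{Maz2,AC}.

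\subsection{The Coulomb Gauge at Infinity}

By the direct method, minimize $\|(A_0+a)^u-A_0\|_{L^2(U_0)}$ over all $W^{1,2}_\loc$ gauge transformations of $\bar P$ over $U_0$. We again write $A_0+a$ for the result. The new form $a$ lies in $L^2(U_0)$ but need not be tangential. The function $|F|$ is unchanged.

We express forms in the frames $\ext r/r$, $\ext x^i/r$, using finitely many charts of $\Sigma$ over which $\bar P$ is trivial. A \emph{$0$-derivative} is a product of the operators $r\partial_r$ and $r\partial_{x^i}$, possibly the empty one. Let $\cW$ be the space of smooth $\ad\bar P$-valued forms, defined for small $r>0$, all of whose $0$-derivatives are square integrable near $\Sigma$.

Consider a coordinate ball of radius $\rho/2$ about a point with $r=\rho$, rescaled to $B_1$. The metrics induced by $\go$ on these balls are bounded in $C^\infty$, together with their inverses. We use a cover by such balls with bounded multiplicity. Sobolev's inequality then shows that members of $\cW$ tend to zero at $\Sigma$ with all their $0$-derivatives, so $\cW$ is closed under products. Likewise, let $L$ be uniformly elliptic for $\go$, with coefficients whose $0$-derivatives are bounded. For smooth $w$, interior estimates give
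\begin{equation}\label{elliptic}
w\in L^2\,,\quad Lw\in\cW\quad\Longrightarrow\quad w\in\cW\,.
\end{equation}

\begin{lemma}\label{inW}
The set $S$ is compact, and $a\in\cW$.
\end{lemma}

\begin{proof}
On the rescaled balls, the form $A_0$ is $O(\rho)$ in every $C^n$ norm. The $L^2$ norms of $a$ and $F$ there tend to zero uniformly as $\rho\to0$, because $a$ and $|F|-|F_0|$ lie in $L^2(U_0)$. Proposition~\ref{epsilon} therefore shows that $a$ is smooth for small $r>0$, with bounded $0$-derivatives. In particular $S$ avoids a neighborhood of $\Sigma$.

Put $\Delta_0:=\ext_{A_0}^*\ext_{A_0}+\ext_{A_0}\ext_{A_0}^*$. Equations~\eqref{YM} and~\eqref{coulomb} give
\begin{equation}\label{aeq}
\Delta_0a+F_0*a+a*\nabla a+a*a*a=-J_0\,.
\end{equation}
Here $\nabla$ is the Levi-Civita connection of $\go$ coupled to $A_0$, and $*$ denotes a multilinear contraction. In our frames all coefficients of~\eqref{aeq} are smooth up to $\Sigma$, and $J_0$ is $r^{d-2}$ times a smooth section. Hence $J_0\in\cW$. Now read~\eqref{aeq} as a linear equation for $a$ and apply~\eqref{elliptic}.
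\end{proof}

\subsection{Tangential Regularity}

The next estimate is a twisted form of the spectral gap at infinity for one-forms; compare~\cite{Maz1}.

\begin{lemma}\label{gap}
For small $t$, every smooth $\ad\bar P$-valued one-form $w$ with compact support in $\{0<r<t\}$ satisfies
$$
\|w\|_{L^2}^2+\|\nabla w\|_{L^2}^2\leq C\langle\Delta_0w,w\rangle_{L^2}\,.
$$
\end{lemma}

\begin{proof}
All norms are taken in $L^2(r<t)$. Put $\xi:=\int_0^rw(\partial_r)\,\ext r$ and $\beta:=w-\ext_{A_0}\xi$. Both vanish near $\Sigma$. The form $\beta$ is tangential and obeys $\partial_r\beta=\iota_{\partial_r}(\ext_{A_0}w-[F_0,\xi])$. By~\eqref{hardy} and~\eqref{sizes},
$$
\|\xi\|\leq C\|w\|\,,\qquad\|\beta\|\leq C\|\ext_{A_0}w\|+Ct^2\|w\|\,.
$$
Now $\|w\|^2=\langle\ext_{A_0}^*w,\xi\rangle+\langle w,\beta\rangle$, so $\|w\|\leq C\|\ext_{A_0}w\|+C\|\ext_{A_0}^*w\|$ for small $t$. The Weitzenb\"ock formula then bounds $\nabla w$.
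\end{proof}

For $\mu\in\R$, let $\cO^\mu$ consist of the smooth sections whose components $f$ in the \emph{ordinary} frames $\ext r$, $\ext x^i$ satisfy $(r\partial_r)^n\partial_x^\alpha f=O(r^\mu)$ for all $n$ and all multi-indices $\alpha$.

\begin{proposition}\label{conormal}
The form $a$ lies in $\cO^{(d-3)/2}$.
\end{proposition}

\begin{proof}
Lift the flow of a vector field $X$ on $\Sigma$ to $\bar P$ using $\bar A$, and extend it independently of $r$. Denote the lifted flow by $\tau_s$ and the corresponding Lie derivative by $\cL_X$. All iterated Lie derivatives of $J_0$ lie in $\cW$. We show by induction on $n$ that
$$
w:=\cL_{X_1}\cdots\cL_{X_n}a\in\cW\,.
$$
The case $n=0$ is Lemma~\ref{inW}.

Let $L$ be the linearization at $a$ of the left side of~\eqref{aeq}. For $n\geq1$, differentiating~\eqref{aeq} gives an equation $Lw=f$. Here $f$ is a Lie derivative of $-J_0$ plus a polynomial, without constant term, in $0$-derivatives of Lie derivatives of $a$ of order less than $n$. The coefficients of this polynomial are smooth up to $\Sigma$.

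Assume the claim up to order $n$, and put $w_s:=(\tau_s^*w-w)/s\in\cW$. If $n\geq1$, then $\cL_Xf\in\cW$, and the Lie derivatives of the coefficients of $L$ are bounded. Subtracting $Lw=f$ from its pullback shows that $L_sw_s$ is bounded in $L^2$ as $s\to0$, where $L_s:=L$. If $n=0$, subtract~\eqref{aeq} from its pullback instead. The same conclusion holds, with $L_s$ the average of the linearizations along the segment from $a$ to $\tau_s^*a$.

In both cases $L_s-\Delta_0$ has order one, and its coefficients tend to zero at $\Sigma$ uniformly in $s$. Let $\zeta(r)$ be a cutoff equal to $1$ near $\Sigma$, with sufficiently small support. Lemma~\ref{gap} applies to $\zeta w_s$ by density, and gives
$$
\|\zeta w_s\|_{L^2}\leq C\|L_s(\zeta w_s)\|_{L^2}\leq C'\,.
$$
For the second inequality, note that $[L_s,\zeta]$ is supported in a compact set on which $a$ is smooth. By Fatou's lemma, $\cL_Xw$ is square integrable near $\Sigma$. Since $L\cL_Xw\in\cW$ by the induction hypothesis,~\eqref{elliptic} completes the induction.

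Thus all derivatives $(r\partial_r)^n\partial_x^\alpha$ of the components of $a$, in the frames $\ext r/r$, $\ext x^i/r$, lie in $L^2(r^{-d}\ext r\,\ext x)$. Apply Sobolev's inequality in the variables $(\log r,x)$ on the slabs $\rho<r<2\rho$. It shows that these derivatives are $O(r^{(d-1)/2})$. Changing to the ordinary frames costs one power of $r$.
\end{proof}

\subsection{The Log Expansion}

We can now prove the main result.

\begin{proof}[Proof of Theorem~\ref{main}]
By Proposition~\ref{exist}, Theorem~\ref{interior} and Lemma~\ref{inW}, the set $S$ satisfies (i). Since $d\geq4$, we have $a\in\cO^{1/2}$. Solve $\partial_ru=-a(\partial_r)u$ with $u|_{r=0}=1$. Gronwall's inequality, applied to this equation and its derivatives, gives $u-1\in\cO^{3/2}$. Hence, for small $r>0$,
$$
(A_0+a)^u=\bar A+b\,,\qquad b\in\cO^{1/2}\mbox{ tangential}\,.
$$
Use this gauge near $\Sigma$, and cover the rest of $M_+\setminus S$ by local gauges in which $A$ is smooth. The transition functions solve~\eqref{gauge} with smooth coefficients, so they are smooth. They define the bundle $P$ and a smooth connection on it with $j[A]=0$.

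\smallskip
To prove (ii), put $\vartheta:=r\partial_r$ and $\nu:=d-3$. For any tangential $b$, the curvature of $\bar A+b$ is $\ext r\wedge\partial_rb$ plus the curvature of $\bar A+b(r)$ on $\Sigma$. Substitute this into $j_c=\sigma^{d-3}\nabla^a(\sigma^{4-d}F_{ac})$, which is computed with $g$. The tangential part of the current is then given by
\begin{equation}\label{ode}
re^{-\omega}j^\top[\bar A+b]=\vartheta(\vartheta-\nu)b-\cR(b)\,,\qquad\cR(b)=rE\,\vartheta b+r^2Q(b,\partial_xb,\partial_x^2b)\,.
\end{equation}
Here $E$ is an endomorphism and $Q$ is a polynomial, both with coefficients smooth up to $\Sigma$. For our solution the left side vanishes.

Let $\mathcal P_n$ be the space of sums of terms $r^\ell(\log r)^mc(x)$, with $c$ smooth, $1\leq\ell\leq n$ and $0\leq m\leq\ell/\nu$. We claim that $b\in\mathcal P_n+\cO^{n+1/2}$ for every $n$. This holds for $n=0$.

Suppose that $b-p\in\cO^{n+1/2}$ with $p\in\mathcal P_n$. Then $\cR(b)-\cR(p)\in\cO^{n+3/2}$. Taylor expansion of the coefficients gives $\cR(b)=p'+f$, with $p'\in\mathcal P_{n+1}$ and $f\in\cO^{n+3/2}$. Since $\cR$ contains a factor $r$, the sum $p'$ has no logarithms at orders $\ell\leq\nu$. For $\ell\neq0,\nu$, the operator $\vartheta(\vartheta-\nu)$ is a bijection on $r^\ell$ times the polynomials in $\log r$ of degree at most $m$. Also
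$$
\vartheta(\vartheta-\nu)(r^\nu\log r)=\nu r^\nu\,.
$$
So $p'=\vartheta(\vartheta-\nu)p''$ for some $p''\in\mathcal P_{n+1}$.

For a real number $c\neq\mu$, the operator $\vartheta-c$ maps $\cO^\mu$ onto itself: integrate from $0$ if $c<\mu$, and from a fixed positive value of $r$ if $c>\mu$. Hence $f=\vartheta(\vartheta-\nu)e$ with $e\in\cO^{n+3/2}$. It follows that $b-p''-e=c_0(x)+c_1(x)r^\nu$, with $c_0$ and $c_1$ smooth. Since $b$ vanishes at $\Sigma$, we have $c_0=0$. The term $c_1r^\nu$ lies in $\mathcal P_{n+1}$ if $\nu\leq n+1$, and in $\cO^{n+3/2}$ otherwise. This proves the claim, and with it (ii).

\smallskip
For (iii), compare $b$ with the smooth form $b_0:=A_0-\bar A$. By~\eqref{formal} and~\eqref{ode},
$$
\vartheta(\vartheta-\nu)b_0-\cR(b_0)=r^\nu e^{(d-5)\omega}k^\top\,.
$$
The terms of order $r^\ell$ in $\cR$ depend only on terms of lower order in its argument. By induction, $b$ and $b_0$ therefore have the same coefficients at all orders $\ell<\nu$. So $\cR(b)$ and $\cR(b_0)$ have the same coefficient $\cR_\nu$ of $r^\nu$. At this order the two equations read
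$$
\nu\,b_{\nu,1}=\cR_\nu\,,\qquad-\cR_\nu=e^{(d-5)\omega}\big|_\Sigma\,\bar k\,.
$$
Since $e^\omega=|\ext\sigma|_g$ along $\Sigma$, this is the stated formula.

If $\bar k\neq0$, then $b$ is not smooth up to $\Sigma$. If $\bar k=0$, there is no logarithm up to order $\nu$. The bijectivity noted above then excludes logarithms at each higher order in turn. Elements of $\cO^{n+1/2}$ are of class $C^n$ up to $\Sigma$, so $b$ is smooth.
\end{proof}

\begin{remark}
The role of $\bar k$ as the first log coefficient was found, at the formal level, in~\cite[Section 4.2]{GLWZ}. Our sign is opposite to the one printed there. It agrees with the Bessel function solution in~\cite[Section 3.1]{GLWZ}. The coefficient $b_{d-3,0}$ is the electric Neumann datum of that paper. Theorem~\ref{main} provides such a datum, coming from a global solution, for every Dirichlet datum.\hfill$\blacklozenge$
\end{remark}

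\subsection{Examples and Consequences}

It remains to prove the other two statements of the introduction.

\begin{proof}[Proof of Proposition~\ref{sharp}]
Let $Y$ be a point if $d=5$, a circle if $d=6$, and a closed hyperbolic $(d-5)$-manifold otherwise. The interior of $M=\bar B^5\times Y$ carries the conformally compact hyperbolic metric
$$
\ext\rho^2+\sinh^2\!\rho\;g_{S^4}+\cosh^2\!\rho\;g_Y\,.
$$
Pull back a nontrivial $SU(2)$-bundle over $S^4$, with any smooth connection, by the map $(x,y)\mapsto x/|x|$. The curvature is $O(|x|^{-2})$, which is square integrable in five dimensions. So the boundary bundle is fillable, with $Z=\{0\}\times Y$.

If this bundle extends over $M\setminus S$, then $S$ meets every slice $\bar B^5\times\{y\}$, because bundles over a ball are trivial. Thus $S$ projects onto $Y$, and $\cH^{d-5}(S)>0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
For (i), give $[0,1]\times\Sigma$ a conformally compact metric that agrees with $\go$ near $\{0\}\times\Sigma$. Prescribe $\bar A$ at both ends. The bundle extends over the cylinder, so Theorem~\ref{main} applies, and we restrict the solution to a collar. Conversely, a solution that is smooth up to $\Sigma$ satisfies~\eqref{formal} with $k=0$, so $\bar k=0$.

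For (ii), let $A_\flat$ be the flat connection. Use its parallel transport in $r$ to identify its bundle over the collar with $\bar P$. Let $\bar A$ tend in $C^\infty$ to the boundary value of $A_\flat$. The recursion producing $A_0$ has finitely many steps, so we may arrange that $A_0\to A_\flat$ and $k\to0$ in $C^\infty$. Then $r_0$ and $\chi$ may be kept fixed, and $\delta\to0$ in Lemma~\ref{coercive}.

Interpolating between $A_0$ and $A_\flat$ outside $U_0$ gives configurations with $\cE\to0$. So Lemma~\ref{coercive} shows that $N(A)\to0$ for the minimizers constructed in Proposition~\ref{exist}. Their energy therefore tends to zero on compact subsets of $M_+$, and also uniformly on the rescaled balls near $\Sigma$. By~\eqref{density}, $S$ is eventually empty.
\end{proof}

\begin{remark}
When $d=3$, formal solutions exist to infinite order~\cite[Theorem 1.2]{GLWZ}, but they need not be realized globally. Take $G=U(1)$ on hyperbolic three-space. A solution smooth on the closed ball obeys $\ext^*_g(\sigma F)=0$, and integration by parts gives $\int\sigma|F|_g^2\,\ext{\rm Vol}(g)=0$. Its boundary connection is therefore flat.\hfill$\blacklozenge$
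\end{remark}

\begin{thebibliography}{99}

\bibitem{Ad} D.~R. Adams, \emph{A note on Riesz potentials}, Duke Math. J. 42 (1975), 765--778.

\bibitem{AC} L. Andersson and P.~T. Chru\'sciel, \emph{Solutions of the constraint equations in general relativity satisfying ``hyperboloidal boundary conditions''}, Dissertationes Math. 355 (1996).

\bibitem{AK} D. Auckly and L. Kapitanski, \emph{Holonomy and Skyrme's model}, Comm. Math. Phys. 240 (2003), 97--122.

\bibitem{BGKW} S. Blitz, A.~R. Gover, J. Kopi\'nski and A. Waldron, \emph{Einstein and Yang--Mills implies conformal Yang--Mills}, arXiv:2601.09975.

\bibitem{BCL} H. Brezis, J.-M. Coron and E.~H. Lieb, \emph{Harmonic maps with defects}, Comm. Math. Phys. 107 (1986), 649--705.

\bibitem{CR} R. Caniato and T. Rivi\`ere, \emph{Coulomb gauges and regularity for stationary weak Yang--Mills connections in supercritical dimension}, arXiv:2411.19910.

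\bibitem{dL} L.~L. de Lima, \emph{Einstein--Yang--Mills fields in conformally compact manifolds}, arXiv:2304.05373.

\bibitem{Gi} M. Giaquinta, \emph{Multiple integrals in the calculus of variations and nonlinear elliptic systems}, Ann. of Math. Studies 105, Princeton, 1983.

\bibitem{GLWZ} A.~R. Gover, E. Latini, A. Waldron and Y. Zhang, \emph{Conformally compact and higher conformal Yang--Mills equations}, arXiv:2311.11458.

\bibitem{GLWZ2} A.~R. Gover, E. Latini, A. Waldron and Y. Zhang, \emph{Renormalized Yang--Mills energy on Poincar\'e--Einstein manifolds}, arXiv:2409.06995.

\bibitem{HKL} R. Hardt, D. Kinderlehrer and F.-H. Lin, \emph{Stable defects of minimizers of constrained variational principles}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 5 (1988), 297--322.

\bibitem{HL} R. Hardt and F.-H. Lin, \emph{Mappings minimizing the $L^p$ norm of the gradient}, Comm. Pure Appl. Math. 40 (1987), 555--588.

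\bibitem{IL} T. Iwaniec and A. Lutoborski, \emph{Integral estimates for null Lagrangians}, Arch. Rational Mech. Anal. 125 (1993), 25--79.

\bibitem{Ji} W. Jiang, \emph{Critical connections and stability in higher conformal Yang--Mills theory}, arXiv:2608.15628.

\bibitem{Lin} F.-H. Lin, \emph{Gradient estimates and blow-up analysis for stationary harmonic maps}, Ann. of Math. 149 (1999), 785--829.

\bibitem{Mar} A. Marini, \emph{Dirichlet and Neumann boundary value problems for Yang--Mills connections}, Comm. Pure Appl. Math. 45 (1992), 1015--1050.

\bibitem{Maz1} R. Mazzeo, \emph{The Hodge cohomology of a conformally compact metric}, J. Differential Geom. 28 (1988), 309--339.

\bibitem{Maz2} R. Mazzeo, \emph{Elliptic theory of differential edge operators I}, Comm. Partial Differential Equations 16 (1991), 1615--1664.

\bibitem{MR} Y. Meyer and T. Rivi\`ere, \emph{A partial regularity result for a class of stationary Yang--Mills fields in high dimension}, Rev. Mat. Iberoamericana 19 (2003), 195--219.

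\bibitem{PR1} M. Petrache and T. Rivi\`ere, \emph{The resolution of the Yang--Mills Plateau problem in super-critical dimensions}, Adv. Math. 316 (2017), 469--540.

\bibitem{PR2} M. Petrache and T. Rivi\`ere, \emph{The space of weak connections in high dimensions}, arXiv:1812.04432.

\bibitem{Pr} P. Price, \emph{A monotonicity formula for Yang--Mills fields}, Manuscripta Math. 43 (1983), 131--166.

\bibitem{Se} S. Sedlacek, \emph{A direct method for minimizing the Yang--Mills functional over $4$-manifolds}, Comm. Math. Phys. 86 (1982), 515--527.

\bibitem{Si} L. Simon, \emph{Lectures on geometric measure theory}, Proc. Centre Math. Anal. Austral. Nat. Univ. 3, 1983.

\bibitem{TT} T. Tao and G. Tian, \emph{A singularity removal theorem for Yang--Mills fields in higher dimensions}, J. Amer. Math. Soc. 17 (2004), 557--593.

\bibitem{Ti} G. Tian, \emph{Gauge theory and calibrated geometry, I}, Ann. of Math. 151 (2000), 193--268.

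\bibitem{Us} M. Usula, \emph{Yang--Mills connections on conformally compact manifolds}, arXiv:2006.12315.

\bibitem{Wa} Y. Wang, \emph{Sharp estimate of global Coulomb gauge}, arXiv:1808.01685.

\bibitem{Wi} E. Witten, \emph{Anti de Sitter space and holography}, Adv. Theor. Math. Phys. 2 (1998), 253--291.

\end{thebibliography}

\end{document}
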